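\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\def\dd{\mathrm{d}}
\def\R{\mathbb{R}}
\def\E{\mathbb{E}}
\def\eps{\varepsilon}
\def\one{\mathbf{1}}
\def\cA{\mathcal{A}}
\def\cC{\mathcal{C}}
\def\cD{\mathcal{D}}
\def\cG{\mathcal{G}}
\def\cN{\mathcal{N}}
\def\cP{\mathcal{P}}
\def\cS{\mathcal{S}}
\def\cT{\mathcal{T}}
\def\cV{\mathcal{V}}
\def\ff{\mathfrak{f}}
\def\fB{\mathfrak{B}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{deff}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[A Rayleigh gas with power law forces]{The Derivation of the Non-Cutoff Linear Boltzmann Equation from a Rayleigh Gas with Power Law Forces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A tagged particle is coupled to $N$ mutually non-interacting background particles by a potential of infinite range, and all particles obey Newton's equations. The potential is not truncated and may decay like $|x|^{-s}$ for any $s>3$. This covers Maxwell molecules, all hard power laws and the Lennard-Jones potential. We prove that in the Boltzmann-Grad limit the tagged particle converges, on every finite time interval, to the jump process of the linear Boltzmann equation without angular cut-off. The background may be spatially inhomogeneous and far from equilibrium. Molecular chaos is obtained from a change of variables which moves the next collision partner and screens the effect of this move on the past to exponential precision.
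\end{abstract}

\maketitle

\section{Introduction}

Maxwell built his kinetic theory on molecules which repel each other with an inverse power of their distance \cite{Max}. The rigorous derivation of kinetic equations from Newton's laws, a part of Hilbert's Sixth Problem, has nevertheless been confined almost entirely to forces of finite range. Lanford \cite{Lan} obtained the Boltzmann equation from hard spheres for short times, and compactly supported potentials were treated in \cite{GST,PSS}. The restriction to short times was removed by Deng, Hani and Ma \cite{DHM} for hard spheres and by Deng, Jiang and Wu \cite{DJW} for short-range potentials.

A potential of infinite range has infinite cross-section and leads to a Boltzmann equation without angular cut-off. Deriving this equation is a well-known open problem, see \cite{PS}. Here we solve it for the Rayleigh gas, for all power laws that are integrable at infinity.

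\subsection{Potentials of Infinite Range}

The derivations in the literature either truncate the potential or assume that it decays extremely fast. Desvillettes and Pulvirenti \cite{DP} consider a Lorentz gas with a power law that is cut off at a distance which diverges in microscopic units. Le Bihan \cite{LB} obtains the linearized equation without cut-off as a limit of systems with compactly supported potentials. Ayi \cite{Ayi} treats a tagged particle in an interacting gas at equilibrium, with a potential that decays like an iterated exponential. The result closest to ours is due to Egginton and Theil \cite{ET}, who treat a Rayleigh gas whose potential decays faster than $\exp(-C|x|^{3/2})$. For untruncated power laws, the kinetic equations to be expected are identified in \cite{NSV}.

Fast decay is used in order to compare trajectories with those of a truncated system. For a power law such a comparison is not available. If $\eps$ is the length scale of the potential, weak encounters can amplify perturbations at a rate of about $\eps^{-2/(s+3)}$, whereas the force from a distant particle is only polynomially small in $\eps$. The past of the tagged particle may therefore depend, by an amount of order one, on the exact position of the particle that it will hit next. No collision partner is independent of the past, and the series expansions and collision trees of the finite range theory cannot be set up.

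\subsection{The Lorentz and Rayleigh Gas}

In the Lorentz gas the background is frozen. For random scatterers of finite range the linear Boltzmann equation was derived in \cite{Gal,Spo}. In the Rayleigh gas the background particles move, but interact only with the tagged particle. Matthies, Stone and Theil \cite{MST} derived the linear Boltzmann equation for arbitrary times, for hard spheres and a non-equilibrium background which is not deflected. Inhomogeneous backgrounds were added in \cite{MSto} and short-range Newtonian forces in \cite{MSyn}. A linear Landau equation is obtained from a mean field coupling in \cite{BLB}.

With power law forces, a moving background brings difficulties which a frozen one does not. The particles recoil, so the force field depends on the whole history of the tagged particle. The number of particles that have been deflected diverges, and any of them might be met again. Away from equilibrium there is also no invariant measure from which to draw a priori bounds. We treat all of these effects.

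\section{Model and Main Result}

Let $U=\R^3/\mathbb Z^3$. The tagged particle has mass $1$ and state $(X,V)\in U\times\R^3$. There are $N$ background particles of mass $m>0$ with states $(x_i,v_i)$. Given a potential $\phi$, put
\[
F_\eps(x)=-\nabla\sum_{k\in\mathbb Z^3}\phi\Big(\frac{x+k}{\eps}\Big),\qquad N\eps^2=1 .
\]
The equations of motion are
\begin{equation}\label{eq-newton}
\ddot X=\sum_{i=1}^N F_\eps(X-x_i),\qquad m\ddot x_i=-F_\eps(X-x_i).
\end{equation}
At time zero all particles are independent. The tagged particle has density $f_0$ and each background particle has density $g_0$. We write $g_t(x,v)=g_0(x-tv,v)$.

\begin{deff}\label{def-adm}
A radial potential $\phi\in C^2(\R^3\setminus\{0\})$ is admissible if the following hold for some $s>3$, $q\ge2$ and $c,C>0$.
\begin{enumerate}
\item $\phi(x)\to+\infty$ as $x\to0$, and $|\nabla\phi(x)|\le C|x|^{-q}$ for $|x|\le1$.
\item $\phi$ extends holomorphically to $\{x+ix':|x|>C,\ |x'|<c|x|\}$ and is bounded there by $C|x|^{-s}$.
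\end{enumerate}
Probability densities $f_0,g_0$ on $U\times\R^3$ are admissible if $\int f_0|v|<\infty$, if $g_0$ is positive, bounded and $C^1$, and if
\[
|\nabla_{x,v}\log g_0|\le C(1+|v|),\qquad \int\bar g(v)(1+|v|^2)\,\dd v<\infty,\qquad \bar g(v):=\sup_xg_0(x,v).
\]
\end{deff}

By conservation of energy, \eqref{eq-newton} has a global solution whenever no $x_i$ equals $X$ initially.

Let $\Delta_v(u,b)$ be the change of the tagged velocity when it is scattered, through $\phi$, by a single background particle with incoming relative velocity $u$ and impact vector $b\in u^\perp$. The linear Boltzmann equation in weak form is
\begin{equation}\label{eq-linboltz}
\begin{gathered}
\frac{\dd}{\dd t}\int f_t\,\psi=\int f_t\,(v\cdot\nabla_x\psi+L_t\psi),\qquad\psi\in C_c^1(U\times\R^3),\\
L_t\psi(x,v)=\int_{\R^3}\int_{u^\perp}g_t(x,v+u)\,\big[\psi(x,v+\Delta_v(u,b))-\psi(x,v)\big]\,|u|\,\dd b\,\dd u .
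\end{gathered}
\end{equation}
The \emph{Boltzmann process} is the Markov process with generator $v\cdot\nabla_x+L_t$. It is constructed in section~\ref{sec:ideal} as the limit of its cut-off approximations.

\begin{thm}\label{thm-main}
Let $\phi$, $f_0$, $g_0$ be admissible and $m>0$. As $N\to\infty$, the finite dimensional distributions of $(X(t),V(t))_{t\ge0}$ converge to those of the Boltzmann process with initial law $f_0$. For every $t\ge0$, the density $\hat f^N_t$ of the tagged particle converges weakly in $L^1(U\times\R^3)$ to the law $f_t$ of that process, and $f_t$ solves \eqref{eq-linboltz}.
\end{thm}

\subsection{Remarks}
\begin{enumerate}
\item For $\phi=|x|^{-s}$, the operator $L_t$ has the classical non-cutoff kernel, with velocity dependence $|u|^{1-4/s}$ and a singularity of order $1+2/s$ in the deflection angle. Maxwell molecules are the case $s=4$.
\item The potential need not be repulsive. The potentials $|x|^{-12}-|x|^{-6}$ and $e^{-|x|}/|x|$ are admissible.
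\item The background may be any finite mixture of Maxwellians with positive $C^1$ weights depending on $x$. It may also have polynomial tails.
\item The condition $s>3$ comes from a count. Perturbations grow at rate at most about $\lambda=\eps^{-2/(s+3)}$, and we need many particles in each cell of side $1/\lambda$ of the six-dimensional phase space. Now $N\lambda^{-6}\to\infty$ exactly when $s>3$. We do not treat $s\le3$, nor a background that interacts with itself.
\item In contrast to \cite{MST}, we do not claim convergence in total variation.
\end{enumerate}

\subsection{Method of Proof}

We adjoin to the tagged particle a third variable, the \emph{load}, which measures the total interaction so far. Section~\ref{sec:ideal} constructs the limit process with this variable and shows that it loses no mass. As in \cite{MST}, this spares us a separate tightness estimate for the particle system.

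Section~\ref{sec:emp} proves molecular chaos, theorem~\ref{thm-emp}. While the load is bounded, the freely transported product measure is almost invariant. It takes over the role of the Gibbs measure in \cite{BLLS,BGS}. We then move an incoming particle by more than the interparticle distance, and adjust all other particles so that the low frequencies of the empirical measure do not change. The adjustment is found by an iteration of the kind used in irregular sampling \cite{FG}. Since the tail of $\phi$ is analytic, the force at a time $r$ earlier then changes by less than $e^{-\lambda r}$, and the past is preserved. Hence the position of the incoming particle is locally uniform given the past, and a static law of large numbers gives the collision rate. The same change of variables shows that recollisions are negligible.

Section~\ref{sec:conv} resolves the two-body collisions and proves theorem~\ref{thm-main}. Two static lemmas are proved in section~\ref{sec:aux}.

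\subsection{Set Up}\label{sec:setup}

Fix $T<\infty$. Constants $c,C$ may depend on $T$, on the data and on the parameters $A,R$ below, but never on $\eps$. All statements are for sufficiently small $\eps$, and $O(\eps^\infty)$ means smaller than every power of $\eps$. Decreasing $s$ preserves admissibility, so we assume $3<s\le4$ and put
\begin{equation}\label{eq-scales}
\begin{gathered}
\eta=\frac{s-3}{200},\qquad \vartheta=1-\eta,\qquad\delta=\eps^\eta,\qquad \Lambda=\eps^{-1/3+\eta},\\
r_0=\eps^{1/3-4\eta},\qquad \ell=\eps^{0.65},\qquad h=\eps^{0.7},\qquad\rho=\eps^{5/6+3\eta},\\
B=\eps^{-1/(s+3)},\qquad\lambda=B^2\le\eps^{-1/3+9\eta}.
\end{gathered}
\end{equation}

Write $y_i=x_i-X\in[-\frac12,\frac12)^3$, $u_i=v_i-V$ and $d_i=|y_i|$. Let $w(y)=|y|^{-q}$ for $|y|\le1$ and $w(y)=|y|^{-s-1}$ for $|y|>1$. The load is
\[
S(t)=\int_0^t\frac1\eps\sum_i(1+|u_i|)\,w(y_i/\eps)\,\dd\tau .
\]
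We put $Z=(X,V,S)$, a point of $E=U\times\R^3\times[0,\infty)$. With $\ff(y,u)=(\nabla\phi(y),(1+|u|)w(y))$ we have
\begin{equation}\label{eq-load}
\frac{\dd}{\dd t}(V,S)=\frac1\eps\sum_i\ff(y_i/\eps,u_i)+O(\eps^{s-2}),\qquad |\dot V|+m\sum_i|\dot v_i|\le C_0\dot S .
\end{equation}
The error term comes from the periodic images. We take $C_0$ so large that also $|\nabla\phi|\le C_0w$.

With $\eps$ as the unit of length and time, an isolated pair obeys
\[
y'=u,\qquad u'=-(1+1/m)\nabla\phi(y),\qquad (V,S)'=\ff(y,u).
\]
We use the following facts of classical scattering theory \cite[Section XI.2]{RS}. The singularity of $\phi$ plays no role in them, because orbits of bounded energy avoid it. For $(y,u)\in\cD:=\R^3\times(\R^3\setminus\{0\})$ there is exactly one orbit asymptotic to $y+\theta u$ as $\theta\to-\infty$. Let $\Omega(y,u)$ be its state at $\theta=0$. The map $\Omega$ is a homeomorphism onto an open set $\cD^+$. It is the locally uniform limit of the free flow over a long negative time followed by the two-body flow over the opposite time. Almost every such orbit escapes as $\theta\to+\infty$. Almost every state outside $\cD^+$ has an orbit that is bounded in the past.

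The partial and total increments of $(V,S)$ in a collision are
\[
J(y,u)=\int_{-\infty}^0\ff(\Omega(y+\theta u,u))\,\dd\theta,\qquad \Delta(u,b)=(\Delta_v,\Delta_S)=\lim_{\theta\to\infty}J(b+\theta u,u).
\]
We write $Z+J$ for $(X,(V,S)+J)$.

\section{The Idealized Distribution}\label{sec:ideal}

For $z=(x,v,\sigma)\in E$ define
\[
\mathcal L_t\psi(z)=\int_{\R^3}\int_{u^\perp}g_t(x,v+u)\,[\psi(z+\Delta(u,b))-\psi(z)]\,|u|\,\dd b\,\dd u,\qquad\cG_t=v\cdot\nabla_x+\mathcal L_t .
\]
Let $\cG^n_t$ be obtained by restricting the integral to $|u|,|b|\le n$. It has bounded jump rate, so it generates Markov transition operators $\cP^n_{\tau,t}$.

\begin{thm}\label{thm-ideal}
The operators $\cP^n_{\tau,t}$ converge to Markov transition operators $\cP_{\tau,t}$. For $\psi\in C^1_c(E)$, the functions $\psi^n(\tau)=\cP^n_{\tau,t}\psi$ are $C^1$ on $[0,t]\times E$, have a common compact support, and satisfy
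\begin{equation}\label{eq-dual}
\sup|\psi^n(\tau)-\cP_{\tau,t}\psi|\to0,\qquad\sup|(\partial_\tau+\cG_\tau)\psi^n|\to0 .
\end{equation}
If the limit process starts from $f_0\otimes\delta_0$, the law $f_t$ of its first two components solves \eqref{eq-linboltz}.
\end{thm}

The jump rates do not depend on $\sigma$. So the first two components form a Markov process, which is the Boltzmann process.

\begin{proof}
Let $b_0(u)=C(1+|u|^{-2/s})$ with $C$ large. If $|b|\ge b_0$, a continuity argument shows that the relative velocity stays within $|u|/10$ of $u$ and that the orbit stays at distance at least $c(|b|+|\theta u|)$ from the origin. Hence $|\Delta|\le C(1+|u|^{-1})|b|^{-s}$, and
\begin{equation}\label{eq-cross}
|u|\,b_0^2\le C(|u|+|u|^{-1/3}),\qquad\int_{|b|\ge b_0}|u|\,|\Delta|\,\dd b\le C(1+|u|).
\end{equation}
It follows that $\bar g(v+u)(1+|v+u|)\min(1,|\Delta|)$ is integrable with respect to $|u|\,\dd b\,\dd u$, with tails that are uniformly small for bounded $v$.

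Let $\psi$ be supported in $\{\sigma\le A,\ |v|\le A\}$. Since $|\Delta_v|\le C_0\Delta_S$, the compact set $\{\sigma\le A,\ |v|\le A+C_0(A-\sigma)\}$ cannot be entered from outside. So it supports every $\psi^n$. The Duhamel series shows that $\psi^n$ is $C^1$.

The jump $\Delta$ does not depend on $z$. Therefore $\nabla\psi^n$ solves the same backward equation as $\psi^n$, with a source in which the derivative falls on $v$ or on $g_t$. By \eqref{eq-cross}, this source is at most $C(1+\sup|\nabla\psi^n|)$. Gronwall's inequality bounds $\nabla\psi^n$ uniformly in $n$. Consequently $(\cG_\tau-\cG^n_\tau)\psi^n\to0$ uniformly, which is the second part of \eqref{eq-dual}. For $n'>n$ the function $\psi^n$ solves the backward equation for $\cG^{n'}$ up to an error of the same size, so $(\psi^n)$ is uniformly Cauchy. This defines sub-Markov transition operators $\cP_{\tau,t}$.

We check that no mass is lost. Conservation of energy gives $|v+\Delta_v|\le|v|+\sqrt m\,|v+u|$. Use this for $|b|<b_0$, and use \eqref{eq-cross}, to obtain
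\[
\cG_t^n(1+|v|)\le C(1+|v|).
\]
So the maximal speed on $[0,T]$ is tight and the mean speed is bounded, uniformly in $n$. While the speed is bounded, the mean of $\sum\min(1,\Delta_S)$ over all jumps is bounded. Also, the rate of jumps with $\Delta_S>K$ tends to zero as $K\to\infty$, because $\Delta_S<\infty$ almost everywhere. Hence the third component is tight too.

The forward equation with test functions in $C^1_c(E)$ passes to the limit $n\to\infty$. Now take test functions $\psi(x,v)\chi(\sigma/A)$, where $\chi$ is a cut-off, and let $A\to\infty$. Their images under $\cG_t$ are bounded by $C(1+|v|)$, so dominated convergence gives \eqref{eq-linboltz}.
\end{proof}

\section{The Empirical Distribution}\label{sec:emp}

All laws depend linearly on $f_0$ and are contractions in total variation. So we assume from now on that $f_0$ is bounded. We write $\mathbb P$ and $\E$ for the law of the particle system and its expectation. A \emph{history function} up to time $t$ is a finite product $H=\prod_k\chi_k(Z(t_k))$ with $\chi_k\in C_c(E)$ and $t_k\le t$.

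The main result of this section says that the particles which will collide a time $h$ later have the expected intensity, whatever the history.

\begin{thm}\label{thm-emp}
Let $\Xi\in C_c(E\times\cD)$ and let $H$ be a history function up to time $t$. Then, uniformly in $t\in[r_0,T]$,
\[
\E\bigg[H\bigg(\frac1\eps\sum_i\Xi\Big(Z,\frac{y_i+hu_i}\eps,u_i\Big)-\int_\cD\Xi(Z,y,u)\,g_t(X,V+u)\,\dd y\,\dd u\bigg)\bigg]\to0,
\]
where all particle variables are evaluated at time $t$.
\end{thm}

\subsection{A priori bounds}

Let $\Pi_t$ be the $\sigma$-finite measure on trajectories under which the data at time $t$ have distribution
\[
\dd X\,\dd V\prod_ig_t(x_i,v_i)\,\dd x_i\,\dd v_i .
\]
Thus $\mathbb P\le C\Pi_0$. Let $\cA_A(t_1,t_2)$ be the set of trajectories with $S(t_2)-S(t_1)\le A$ and $|V|\le A$ on $[t_1,t_2]$. By \eqref{eq-load}, if $Z(t)$ lies in a given compact set, then the trajectory lies in $\cA_A(0,t)$ for some fixed $A$.

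\begin{lem}\label{lem-apriori}
On $\cA=\cA_A(t_1,t_2)$ the following hold for $t,t'\in[t_1,t_2]$.
\begin{enumerate}
\item[(i)] $\Pi_{t'}\le C\Pi_t$.
\item[(ii)] If $t_2-t_1\ge h$, or if all $d_i(t_1)\ge\eps$, then all $d_i(t)\ge c\eps$.
\item[(iii)] For $\Phi\ge0$ and $g_A(u)=\int_{|V|\le A}\bar g(V+u)\,\dd V$,
\[
\int_\cA\sum_i\Phi(y_i(t),u_i(t))\,\dd\Pi_{t'}\le CN\int\Phi(y,u)\,g_A(u)\,\dd y\,\dd u .
\]
\end{enumerate}
\end{lem}

\begin{proof}
By Liouville's theorem, $\dd\Pi_{t'}/\dd\Pi_t$ is the ratio of the values of $\prod_ig_\tau(x_i(\tau),v_i(\tau))$ at $\tau=t'$ and $\tau=t$. The function $g_\tau$ is constant along free motion. So the logarithm of this product has derivative at most $C\sum_i(1+|v_i|)|\dot v_i|\le C\dot S$ in absolute value. This proves (i), and (iii) follows.

For (ii), suppose that $d_i=a\eps$ at some time, with $a<1/2$. If $d_i$ crosses $[a\eps,2a\eps]$, the load increases by at least $c/a$. Otherwise $d_i<\eps$ throughout. This is excluded if $d_i(t_1)\ge\eps$, and it costs a load $h/\eps>A$ if $t_2-t_1\ge h$.
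\end{proof}

The function $w$ is integrable away from the origin, and $\min_id_i(0)\ge\eps$ with probability $1-O(\eps)$. Hence
\begin{equation}\label{eq-rate}
\E\big[\one_{\cA_A(0,t)}\dot S(t)\big]\le C\quad\text{for }t\ge h,
\end{equation}
and the same holds for $t<h$ outside an event of probability $O(\eps)$. Stopping when the load has grown by $1$, we deduce that for every $\beta>0$
\begin{equation}\label{eq-cont}
\sup_{t\le T}\,\mathbb P\big(\cA_A(0,t),\ S(t+r_0)-S(t)>\beta\big)\to0 .
\end{equation}

The next lemma describes the dynamics over times of order $r_0$.

\begin{lem}[Isolation]\label{lem-iso}
Fix $t$ and $R$. Condition $\Pi_t$ on the values of $(X,V,x_1,v_1)$ at time $t$. Let $Y$ be an $R$-Lipschitz path on $[t-r_0,t+r_0]$ which depends only on these values. There is an event $\cN$, of conditional probability $1-o(1)$ uniformly in the conditioning, with the following property. On every subinterval containing $t$ on which $|X-Y|\le\rho/2$ and $|V|\le R$,
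\begin{gather}
d_i\ge\rho\ \text{ for }i\ge2,\qquad d_i\ge\eps^{3/5}\ \text{ if also }|v_i(t)-v_1(t)|\le\eps^{1/4},\label{eq-iso1}\\
\int\sum_{i\ge2}(1+|u_i|)\,\eps^sd_i^{-s-1}\,\dd\tau\le C\eps^{1/2+20\eta}.\label{eq-iso2}
\end{gather}
\end{lem}

\begin{proof}
See section~\ref{sec:aux}.
\end{proof}

\subsection{Screening}

We write $\zeta=(x,v)$ for points of $U\times\R^3$, and $|\zeta-\zeta'|$ for their distance.

\begin{lem}[Screening]\label{lem-screen}
Fix a cube $\cV\subset\R^3$ and $t\le T$. There are $\kappa>0$ and a set $\cS$ of configurations $(\zeta_2,\dots,\zeta_N)$, of probability $1-O(\eps^\infty)$ under $g_t^{\otimes(N-1)}$, with the following property. Consider the configurations obtained from $\cS$ by moving each position by less than $\kappa/\Lambda$ and adding any $\zeta_1$ with $\operatorname{dist}(v_1,\cV^c)\ge1$. On these there are functions $c_1,\dots,c_N$, which are $C^1$ in the positions, such that $c_1=1$, $c_i=0$ if $v_i\notin\cV$, and
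\begin{equation}\label{eq-c}
|c_i|\le Ce^{-(\Lambda|\zeta_i-\zeta_1|)^\vartheta},\qquad\sum_i|c_i|\le C,\qquad\sum_i|\nabla_{x_i}c_i|\le C\Lambda .
\end{equation}
Moreover, if $L\le1/10$ and $\psi$ is holomorphic on the complex ball of radius $2L$ about $\zeta_1$, then
\begin{equation}\label{eq-screen}
\bigg|\sum_{|\zeta_i-\zeta_1|\le L}c_i\,\psi(\zeta_i)\bigg|\le CN\sup|\psi|\;e^{-(\Lambda L/2)^\vartheta}.
\end{equation}
\end{lem}

\begin{proof}
See section~\ref{sec:aux}.
\end{proof}

Fix $t\in[r_0,T]$. We refer to the time $t-r$ as \emph{lag} $r$. For $\bar r\in[r_0,t]$, describe the background data at lag $\bar r$ by
\[
\zeta_i=\big(x_i(t-\bar r)+\bar r\,v_i(t-\bar r),\ v_i(t-\bar r)\big).
\]
Under $\Pi_{t-\bar r}$ these are independent with density $g_t$. Let $\cS_{\bar r}$ be the event that $(\zeta_i)_{i\ge2}\in\cS$.

For $z\in\R^3$ with $|z|\le2\ell$, let $\Theta_{\bar r,z}$ be the time-one map of
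\begin{equation}\label{eq-flow}
\partial_\alpha x_i=c_i\,z,\qquad i=1,\dots,N,
\end{equation}
acting on the data at lag $\bar r$. All velocities and the state of the tagged particle at that lag are kept fixed. Since $\ell\Lambda\to0$, this map is defined on $\cS_{\bar r}$ when $\operatorname{dist}(v_1,\cV^c)\ge1$, and it is injective. By \eqref{eq-c}, its Jacobian is $1+O(\ell\Lambda)$, and it changes $\prod_ig_t(\zeta_i)$ by a factor $1+O(\ell)$. Therefore
\begin{equation}\label{eq-jac}
\Theta_{\bar r,z}\text{ preserves }\Pi_{t-\bar r},\text{ and }\Theta_{t,z}\text{ preserves }\mathbb P,\text{ up to a factor }1+o(1).
\end{equation}

\subsection{Good histories}

Fix $A$, $R$ and a unit vector $e$. Let $\fB=\{p\in\R^3:|p|\le\ell,\ p\cdot e\le0\}$. For $p\in\fB$ let $\cT_p$ be the event that at time $t$
\[
|y_1+hu_1-p|\le R\eps,\qquad|u_1|\le R,\qquad u_1\cdot e\ge1/R .
\]
Let $\cN$ be the event of lemma~\ref{lem-iso} for the straight line $Y(t-r)=X(t)-rV(t)$, with Lipschitz bound $A$. Take $\cV$ so large that $\operatorname{dist}(v_1,\cV^c)\ge1$ at lag $\bar r$ on $\cT_p\cap\cA_A(t-\bar r,t)$.

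We measure how bad the past is by a penalty. Put
\[
\Gamma(d)=d^{-1}\min(1,\eps B/d)^{s+1},\qquad D(r)=|X(t)-rv_1(t)-X(t-r)|,
\]
and define, for $r\ge r_0$,
\begin{gather*}
\gamma_1(r)=\frac{\delta}{\lambda r}\sum_i(1+|u_i|)\,\Gamma(d_i)\Big|_{\text{lag }r},\qquad\gamma_2(r)=\frac1{\delta^{3/2}r}\Big(1+\frac{D(r)}{\delta r}\Big)^{-4},\\
\gamma=\gamma_1+\gamma_2,\qquad I(r)=\int_{r_0}^r\gamma(r')\,\dd r'.
\end{gather*}
The term $\gamma_1$ controls the growth of perturbations. The term $\gamma_2$ is large if particle $1$ has been near the tagged particle before.

\begin{prop}\label{prop-shift}
Let $\bar r\in[r_0,t]$ and $p,p'\in\fB$. Suppose that a trajectory belongs to $\cA_A(t-\bar r,t)\cap\cT_p\cap\cN\cap\cS_{\bar r}$ and satisfies $I(\bar r)\le2$. Denote by primes its image under $\Theta_{\bar r,p'-p}$, and count loads from lag $\bar r$. Then, uniformly,
\[
\sup_{[t-\bar r,t]}|Z'-Z|=o(1),\qquad\gamma'=(1+o(1))\gamma\ \text{ on }[r_0,\bar r],
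\]
and at time $t$
\[
|y_1'-y_1-(p'-p)|\le\eps^{1.1},\qquad|u_1'-u_1|\le\eps^{0.8}.
\]
\end{prop}

\begin{proof}
Put $z=p'-p$ and $M_i=\nabla F_\eps(X-x_i)$. We call the lags $r\le r_0$ \emph{near} and the others \emph{far}.

\smallskip\noindent\emph{Step 1: the original trajectory at near lags.}
Follow the trajectory backwards from $t$. As long as $|X-Y|\le\rho/2$ and $d_1\ge(h+r)/(2R)$, particle $1$ contributes at most $C(\eps/h)^s\le C\eps^{0.9}$ to the load. By \eqref{eq-iso2}, the total load is then $O(\eps^{1/2+20\eta})$. This gives $|X-Y|\le C\eps^{5/6+16\eta}\ll\rho$ and
\begin{equation}\label{eq-y1}
y_1(t-r)=p-(h+r)\,u_1(t)+O(\eps+r\eps^{1/2}).
\end{equation}
Take the scalar product of \eqref{eq-y1} with $e$. Both assumptions then hold with room to spare, so they persist up to $r=r_0$. Thus \eqref{eq-iso1}, \eqref{eq-iso2} and \eqref{eq-y1} hold at all near lags.

\smallskip\noindent\emph{Step 2: a continuity hypothesis.}
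Consider the trajectories generated by the flow \eqref{eq-flow}. We work on the maximal interval of $\alpha\in[0,1]$, starting at $0$, on which the following hold.
\begin{enumerate}
\item[(H1)] The trajectory lies in $\cA_{2A}(t-\bar r,t)$, and $I(\bar r)\le3$.
\item[(H2)] At near lags and for $i\ge2$, the quantities $d_i$ and $1+|u_i|$ are within a factor $2$ of their values at $\alpha=0$.
\item[(H3)] At near lags, $y_1-\alpha z$ and $u_1$ differ from their values at $\alpha=0$ by at most $\eps$ and $\eps^{1/2}$ respectively.
\end{enumerate}
By (H1) and lemma~\ref{lem-apriori}(ii), we have $d_i\ge c\eps$ and $|M_i|\le C\eps^sd_i^{-s-2}$. Since $p+\alpha z\in\fB$, \eqref{eq-y1} and (H3) give $d_1\ge(h+r)/(2R)$ at near lags, and $d_1(t)\le2\ell$. Hence, with integrals taken over the near lags,
\begin{equation}\label{eq-near}
\int\dot S\le C\eps^{1/2+20\eta},\qquad\int|M_1|\le C\eps^{0.2},\qquad r_0\int\sum_i|M_i|\le C\eps^{13\eta}.
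\end{equation}
For the last bound we divided \eqref{eq-iso2} by $\rho$.

\smallskip\noindent\emph{Step 3: particles close to particle $1$ stay away from the tagged particle.}
Let $K$ be a large constant. We claim that $D(r)\ge K\delta r$ on $[r_0,\bar r]$. The function $D$ is Lipschitz, and $D(r_0)\ge r_0/(2R)$ by \eqref{eq-near}. If the claim failed at $r$, we would have $D(r')\le2K\delta r'$ on a subinterval of $[r_0,r]$ of length $c\delta r$ ending at $r$. This interval would contribute $c\delta^{-1/2}>3$ to $I(\bar r)$, contradicting (H1).

Suppose that a particle is at distance at least $\delta r'$ from $X$ at all lags $r'\in[r,\bar r]$. Since $\eps^s\delta^{-s-2}r_0^{-s}\le\eps^2$, integration of the force shows that between these lags
\begin{equation}\label{eq-defl}
\text{its velocity changes by }O(\eps^2\delta)\text{, and it is deflected by }O(\eps^2\delta r).
\end{equation}
Here the deflection is measured at lag $r$, from the straight line through its state at lag $\bar r$.

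We have $d_1(t)\ll\delta r_0$, and $v_1$ varies by $O(\eps^{1/2})$ at near lags. A continuity argument in $r$, with the same bound on the force, shows that particle $1$ is within $o(\delta r)$ of $X(t)-rv_1(t)$ at every far lag $r$. By \eqref{eq-defl}, the straight line with data $\zeta_1$ is then at distance at least $(K-1)\delta r$ from $X(t-r)$.

Now freeze the path $X$. For complex $\zeta=(x,v)$ with $|\zeta-\zeta_1|<3\delta r$, let $\hat x(r';\zeta)$, $r'\in[r,\bar r]$, solve the second equation of \eqref{eq-newton} with state $(x-\bar rv,v)$ at lag $\bar r$. The corresponding straight line is within $3(1+T)\delta r'$ of that of $\zeta_1$. For $K$ large it lies well inside the region where $F_\eps(X-\cdot)$ is holomorphic and bounded by $C\eps^s(\delta r')^{-s-1}$. Picard iteration shows that $\hat x$ exists, is holomorphic in $\zeta$ and obeys \eqref{eq-defl}. By Cauchy's estimate, for $|\zeta-\zeta_1|\le2\delta r$,
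\begin{equation}\label{eq-hatx}
\partial_x\hat x(r;\zeta)=\mathrm{Id}+O(\eps^2),\qquad\partial_r\partial_x\hat x(r;\zeta)=O(\eps^2/r_0).
\end{equation}
Put $\cC(r)=\{i:|\zeta_i-\zeta_1|\le\delta r\}$. A particle $i\in\cC(r)$ follows $\hat x(\cdot\,;\zeta_i)$ at all lags beyond $r$, because it interacts only with the tagged particle.

\smallskip\noindent\emph{Step 4: the variation at far lags.}
Let $\xi_0=\partial_\alpha X$ and $\xi_i=\partial_\alpha x_i$. Then
\begin{equation}\label{eq-lin}
\ddot\xi_0=\sum_iM_i(\xi_0-\xi_i),\qquad m\ddot\xi_i=-M_i(\xi_0-\xi_i).
\end{equation}
At lag $\bar r$ we have $\xi_0=0$ and $\xi_i=c_iz$, and all time derivatives vanish. At lag $r$ put
\[
\tilde\xi_i=\xi_i-c_i\,\partial_x\hat x(r;\zeta_i)\,z\quad\text{if }i\in\cC(r),
\]
and $\tilde\xi_i=\xi_i$ otherwise, including $i=0$. The subtracted term solves $m\ddot\xi=M_i\xi$. So the $\tilde\xi_i$ solve \eqref{eq-lin} with three kinds of inhomogeneity.
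\begin{itemize}
\item The equation for $\xi_0$ contains the source
\[
\sum_{i\in\cC(r)}c_i\,\psi_r(\zeta_i),\qquad\psi_r(\zeta)=z\cdot\nabla_x\big[F_\eps(X(t-r)-\hat x(r;\zeta))\big].
\]
\item The pair $(\tilde\xi_i,\dot{\tilde\xi}_i)$ jumps at the lag $r$ at which $i$ leaves $\cC(r)$.
\item The particles outside $\cC(\bar r)$ have non-zero initial data.
\end{itemize}
By \eqref{eq-screen} with $L=\delta r$, and by \eqref{eq-c}, every inhomogeneity at lag $r$ is at most $\eps^{-C}\exp(-(\Lambda\delta r/2)^\vartheta)$.

We next bound the amplification. Let $d=\min_id_i$, $k=\lceil\log_2(1/\eps)\rceil$ and
\[
a=\max\big\{\lambda,\ d^{-1}\min(1,\eps B/d)^k\big\},\qquad\mathcal E=\max_{0\le i\le N}\big(a|\tilde\xi_i|+|\dot{\tilde\xi}_i|\big).
\]
Apart from the inhomogeneities, $\mathcal E$ grows at rate at most $a+|\dot a|/a+C\sum_i|M_i|/a$. We have $a=\lambda$ if $d\ge2\eps B$, so
\[
a+\frac{|\dot a|}a\le\lambda+Ck\sum_i(1+|u_i|)\Gamma(d_i).
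\]
If $d_i\le\eps B$, then $a\ge1/d_i$, and so $|M_i|/a\le C\Gamma(d_i)$. If $d_i>\eps B$, the same bound follows from $a\ge\lambda$ and $(\eps B)^{s+1}=\eps^s/\lambda$. Since $I(\bar r)\le3$, the integral of the rate over the lags $[r_0,r]$ is at most
\[
Ck\lambda r/\delta\le\eps^{-1/3+7\eta}\,r .
\]
On the other hand, $(\Lambda\delta r/2)^\vartheta\ge\eps^{-1/3+3\eta}r$ for $r\le T$, and this is at least $\eps^{-\eta}$ for $r\ge r_0$. Gronwall's inequality gives
\begin{equation}\label{eq-far}
\mathcal E=O(\eps^\infty)\quad\text{at all far lags.}
\end{equation}

\smallskip\noindent\emph{Step 5: the variation at near lags.}
Let $\cC=\cC(r_0)$ and $i\in\cC\setminus\{1\}$. At $\alpha=0$ we have $|\zeta_i-\zeta_1|\le2\delta r_0$. So by \eqref{eq-defl} and \eqref{eq-near}, the original trajectory satisfies $|v_i(t)-v_1(t)|\le\eps^{1/4}$. By \eqref{eq-iso1} and (H2), $d_i\ge\eps^{3/5}/2$ at near lags, and so $\int|M_i|\le Cr_0$.

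At near lags put $\tilde\xi_i=\xi_i-c_iz$ for $i\in\cC$, and $\tilde\xi_i=\xi_i$ otherwise. Let $\mathcal E^*$ be the supremum of $|\tilde\xi_i|+r_0|\dot{\tilde\xi}_i|$ over these lags and all $i\ge0$. From \eqref{eq-lin}, \eqref{eq-hatx} and \eqref{eq-far},
\[
\mathcal E^*\le C\eps^2+Cr_0\,\mathcal E^*\int\sum_i|M_i|+Cr_0\ell\sum_{i\in\cC}|c_i|\int|M_i| .
\]
By \eqref{eq-near}, the second term can be absorbed. By \eqref{eq-near} and \eqref{eq-c}, the third is at most $Cr_0\ell\eps^{0.2}$. Hence, at near lags,
\begin{equation}\label{eq-nearvar}
|\tilde\xi_i|\le C\eps^{1.16},\qquad|\dot\xi_i|\le C\eps^{0.82}.
\end{equation}

\smallskip\noindent\emph{Step 6: conclusion.}
At a far lag $r$, the quantity $|\partial_\alpha\log d_i|$ is $O(\ell/(\delta r))$ for $i\in\cC(r)$ and $O(\eps^\infty)$ otherwise. Also $|\partial_\alpha u_i|\le\eps$. So the logarithmic derivatives of $\dot S$ and $\gamma_1$ are $o(1)$. The same holds for $\gamma_2$, since $|\partial_\alpha D(r)|=o(\delta r)$ by \eqref{eq-far} and \eqref{eq-nearvar}.

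At near lags the load is $o(1)$ by \eqref{eq-near}. For $i\ge2$, the quantity $|\partial_\alpha\log d_i|$ is $O(\ell\eps^{-3/5})$ if $i\in\cC$ and $O(\eps^{1.16}/\rho)$ otherwise. Both are $o(1)$. Finally, \eqref{eq-nearvar} with $c_1=1$ controls $y_1-\alpha z$ and $u_1$.

Integrating in $\alpha$ improves (H1)--(H3) strictly. So they hold on all of $[0,1]$, and the stated bounds follow.
\end{proof}

The event $\cT_p$ has measure $O(\eps^3)$, so a priori bounds alone do not show that its histories are good. We apply the proposition up to the lag at which a history turns bad.

\begin{lem}\label{lem-good}
Let $\mathrm{Good}=\cN\cap\cS_t\cap\{I(t)\le2\}$. Then, uniformly in $p\in\fB$ and $t$,
\[
\eps^{-3}\,\Pi_t\big(\cA_A(0,t)\cap\cT_p\setminus\mathrm{Good}\big)\to0 .
\]
\end{lem}

\begin{proof}
The complement of $\cN$ is negligible by lemma~\ref{lem-iso}. By lemmas~\ref{lem-apriori}(i) and \ref{lem-screen}, the set $\cA_A(t-r,t)\setminus\cS_r$ has measure $O(\eps^\infty)$ for every $r$. On $\cA_{2A}(t-r,t)$ we have $\gamma(r)\le\eps^{-C}\sum_i(1+|v_i(t)|)$. So by the Cauchy-Schwarz inequality, sets of measure $O(\eps^\infty)$ may also be discarded in integrals of $\gamma(r)$.

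We use the inequality
\[
\one_{I(t)>2}\le\frac12\int_{r_0}^t\gamma(r)\,\one_{I(r)\le2}\,\dd r .
\]
Fix $r$ and $p'\in\fB$. Pass from $\Pi_t$ to $\Pi_{t-r}$ by lemma~\ref{lem-apriori}(i). Apply proposition~\ref{prop-shift} with $\bar r=r$, together with \eqref{eq-jac}, and pass back to $\Pi_t$. This gives
\[
\eps^{-3}\int_{\cA_A(0,t)\cap\cT_p\cap\cN}\gamma(r)\one_{I(r)\le2}\,\dd\Pi_t\le C\eps^{-3}\int_{\cA_{2A}(t-r,t)\cap\cT^*_{p'}}\gamma(r)\,\dd\Pi_t+O(\eps^\infty),
\]
where $\cT^*_{p'}$ is defined like $\cT_{p'}$ with $2R$ in place of $R$.

Average over $p'\in\fB$ and use the symmetry of $\Pi_t$ in the background particles. Up to $O(\eps^\infty)$, the right hand side is then at most
\begin{equation}\label{eq-avg}
\int_{\cA_{2A}(t-r,t)}\frac C{N\ell^3}\sum_{i\in\mathcal I}\big(\gamma_1(r)+\gamma_2^{(i)}(r)\big)\,\dd\Pi_t .
\end{equation}
Here $\mathcal I=\{i:d_i(t)\le2\ell,\ |u_i(t)|\le2R\}$, and $\gamma_2^{(i)}$ is $\gamma_2$ with $v_i(t)$ in place of $v_1(t)$.

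Divide velocity space into cubes of side $\delta$. We have $N\ell^3\delta^3\ge\eps^{-0.03}$. By Chernoff's bound, outside a set of measure $O(\eps^\infty)$ each cube contains the velocities of at most $CN\ell^3\delta^3$ particles of $\mathcal I$. In particular $|\mathcal I|\le CN\ell^3$.

Since $N\int\Gamma(|y|)\,\dd y\le C\lambda$, lemma~\ref{lem-apriori}(iii) bounds the contribution of $\gamma_1$ to \eqref{eq-avg} by $C\delta/r$. As a function of $v_i(t)$, the quotient $D(r)/r$ is the distance to a translate of the lattice $r^{-1}\mathbb Z^3$. Whatever this translate is, summation over the cubes bounds the contribution of $\gamma_2$ by $C\delta^{3/2}/r$. Integrating over $r\in[r_0,t]$ gives $C\delta\log(1/\eps)\to0$.
\end{proof}

\begin{proof}[Proof of theorem~\ref{thm-emp}]
By lemma~\ref{lem-apriori}(iii), we may approximate $\Xi$ uniformly, with supports in a fixed compact set. So we may take $\Xi=\chi(Z)\Psi(y,u)$ and absorb $\chi(Z(t))$ into $H$. Then $H$ vanishes outside $\cA_A(0,t)$ for some $A$. By linearity and a partition of unity, we may assume that $H,\Psi\ge0$ and that $\Psi$ is supported in $\{|y|<R,\ |u|<R,\ u\cdot e>1/R\}$. Put
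\[
\Psi_p=\eps^{-3}\,\Psi\Big(\frac{y_1+hu_1-p}\eps,u_1\Big)\Big|_{\text{time }t}.
\]
By symmetry, the first term in the theorem is $\E[H\Psi_0]$.

Let $p,p'\in\fB$ and $\Theta=\Theta_{t,p'-p}$. On $\cA_A(0,t)\cap\cT_p\cap\mathrm{Good}$, proposition~\ref{prop-shift} and uniform continuity give
\[
|H\Psi_p-(H\Psi_{p'})\circ\Theta|=o(\eps^{-3}).
\]
This event has probability $O(\eps^3)$. Lemma~\ref{lem-good} and \eqref{eq-jac} therefore give $\E[H\Psi_p]\le\E[H\Psi_{p'}]+o(1)$. Exchanging $p$ and $p'$ shows that the two expectations agree up to $o(1)$, uniformly.

We may thus replace $\E[H\Psi_0]$ by its average over $\fB$, which is $\E[H\Sigma]$ with
\[
\Sigma=\sum_i\frac1{\eps|\fB|}\int_\fB\Psi\Big(\frac{y_i+hu_i-p}\eps,u_i\Big)\,\dd p .
\]
Under $\Pi_t$, given $(X,V)$ with $|V|\le A$, the summands are independent and bounded by $C\eps^2\ell^{-3}=C\eps^{0.05}$. So $\Sigma$ has mean $\int\Psi(y,u)g_t(X,V+u)\,\dd y\,\dd u+o(1)$ and variance $O(\eps^{0.05})$. Since $\mathbb P\le C\Pi_t$ on the support of $H$, the theorem follows.
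\end{proof}

\section{Convergence}\label{sec:conv}

We now show that the force term in \eqref{eq-load} acts like the collision operator. Below, $\nabla\psi$ denotes the gradient in $(v,\sigma)$.

\begin{prop}\label{prop-gen}
Let $0<\tau\le T$ and $\psi\in C^1_c(E)$. Let $H$ be a history function up to a fixed time before $\tau$. Then, with particle variables evaluated at time $\tau$,
\[
\E\bigg[H\bigg(\frac1\eps\sum_i\ff(y_i/\eps,u_i)\cdot\nabla\psi(Z)-\mathcal L_\tau\psi(Z)\bigg)\bigg]\to0 .
\]
\end{prop}

The proof needs two lemmas. Put $t=\tau-h$.

\begin{lem}\label{lem-pair}
Let $G\in C_c(\cD^+)$ and $\chi\in C_c(E)$, and put $\Xi(z,y,u)=G(\Omega(y,u))\,\chi(z+J(y,u))$. Then $\Xi\in C_c(E\times\cD)$ and
\[
\eps^{-3}\,\E\bigg|\Big[\chi(Z)\,G\Big(\frac{y_1}\eps,u_1\Big)\Big]_{\text{time }\tau}-\Big[\Xi\Big(Z,\frac{y_1+hu_1}\eps,u_1\Big)\Big]_{\text{time }t}\bigg|\to0 .
\]
\end{lem}

\begin{proof}
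The first claim follows from the continuity of $J$ and the properties of $\Omega$. The two terms are non-zero on events $\mathcal K_\tau\subset\cA_A(0,\tau)$ and $\mathcal K_t\subset\cA_A(0,t)$, of probability $O(\eps^3)$. On each of them apply lemma~\ref{lem-iso} at the corresponding time. As $Y$ take the path of the tagged particle in the isolated pair with the same data. By lemma~\ref{lem-apriori}(i), we may assume that $\cN$ holds, at a cost $o(\eps^3)$. It remains to show that the difference is then $o(1)$.

As long as $|X-Y|\le\rho/2$, the other particles and the periodic images change $(V,S)$ by $O(\eps^{1/2})$. Use the rescaled time $\theta\in[-h/\eps,0]$. The isolated orbit satisfies $|y(\theta)|\ge c(1+|\theta|)$. So the deviation $\xi(\theta)$ of $y_1/\eps$ from it obeys, while it is small,
\[
|\xi''|\le C(1+|\theta|)^{-s-2}|\xi|+f,\qquad\int f\,\dd\theta\le C\eps^{1/2}.
\]
The function $(1+|\theta|)^{-s-1}$ is integrable. On $\mathcal K_\tau$ we apply Gronwall's inequality backwards from $\theta=0$, and obtain $|\xi|\le C\eps^{1/2}(1+|\theta|)$ and $|\xi'|\le C\eps^{1/2}$. On $\mathcal K_t$ we apply it forwards from $\theta=-h/\eps$, and obtain $|\xi|+|\xi'|\le C\eps^{1/2}h/\eps=C\eps^{0.2}$.

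The centre of mass of the pair deviates by $O(h\eps^{1/2})$. Hence $|X-Y|=o(\eps)$, and the estimates hold on all of $[t,\tau]$. They show that the true pair may be replaced by the isolated one in the arguments of $\chi$, $G$ and $\Xi$. For the isolated pair the claim follows from the definitions of $\Omega$ and $J$, because $h/\eps\to\infty$.
\end{proof}

\begin{lem}\label{lem-bound}
Bound pairs do not contribute. That is, at time $\tau$,
\[
\E\bigg[\one_{\cA_A(0,\tau)}\,\frac1\eps\sum_i\big(|\ff|\,\one_{(\cD^+)^c}\big)(y_i/\eps,u_i)\bigg]\to0 .
\]
\end{lem}

\begin{proof}
By lemma~\ref{lem-apriori}(ii) and (iii), it suffices to replace $(\cD^+)^c$ by a compact set of states whose past orbits stay in a fixed ball. Along these orbits the load exceeds $A+1$ within a bounded rescaled time. On the event $\cN$ of the previous proof, the true pair follows the isolated one over such a time, up to $o(1)$. This contradicts $S(\tau)\le A$. The complement of $\cN$ contributes $o(1)$.
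\end{proof}

\begin{proof}[Proof of proposition~\ref{prop-gen}]
Choose $\beta_k\in C_c(\cD^+)$ with $0\le\beta_k\uparrow1$ on $\cD^+$. By lemmas~\ref{lem-apriori} and \ref{lem-bound}, replacing $\ff$ by $\beta_k\ff$ causes an error which vanishes when first $\eps\to0$ and then $k\to\infty$.

Apply lemma~\ref{lem-pair} to the components of $\beta_k\ff$ and $\nabla\psi$. Then apply theorem~\ref{thm-emp} at time $t$, and use \eqref{eq-cont} to return to time $\tau$. Up to $o(1)$, the first term in the proposition becomes
\[
\E\bigg[H\int_\cD g_\tau(X,V+u)\,(\beta_k\ff)(\Omega(y,u))\cdot\nabla\psi(Z+J(y,u))\,\dd y\,\dd u\bigg].
\]
Write $y=b+\theta u$, so that $\dd y=|u|\,\dd b\,\dd\theta$ and $\ff(\Omega)=\partial_\theta J$. The integrand vanishes once the load component of $J$ exceeds some $A$. So the integral of its absolute value over $\theta$ is at most $C\bar g(V+u)\min(A,\Delta_S)$, which is integrable by \eqref{eq-cross}.

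On the support of the integrand, $(X,V)$ has a bounded density by lemma~\ref{lem-apriori}(i). Dominated convergence therefore removes $\beta_k$, uniformly in $\eps$. The integral over $\theta$ is then $\psi(Z+\Delta)-\psi(Z)$, and we obtain $\E[H\mathcal L_\tau\psi(Z)]$.
\end{proof}

\begin{proof}[Proof of theorem~\ref{thm-main}]
Let $t_0<t\le T$ and $\psi\in C^1_c(E)$, and let $H$ be a history function up to $t_0$. Take $\psi^n$ from theorem~\ref{thm-ideal} and differentiate $\psi^n(\tau,Z(\tau))$ by means of \eqref{eq-load}. Proposition~\ref{prop-gen} applies for each $\tau\in(t_0,t]$. The bound \eqref{eq-rate} allows dominated convergence in $\tau$, and the interval $[0,r_0]$ is negligible by \eqref{eq-cont}. For fixed $n$ we obtain
\[
\E\big[H\big(\psi(Z(t))-\psi^n(t_0,Z(t_0))\big)\big]=\int_{t_0}^t\E\big[H\,(\partial_\tau+\cG_\tau)\psi^n(\tau,Z(\tau))\big]\,\dd\tau+o(1).
\]
Letting $n\to\infty$ and using \eqref{eq-dual} gives
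\[
\E\big[H\,\psi(Z(t))\big]-\E\big[H\,(\cP_{t_0,t}\psi)(Z(t_0))\big]\to0 .
\]
This extends to $\psi\in C_c(E)$ by density, and $\cP_{t_0,t}\psi\in C_c(E)$. By induction on the number of times, the finite dimensional distributions of $Z$ converge vaguely to those of the process of theorem~\ref{thm-ideal}. The limits have mass one, so the convergence is weak.

In particular $Z(t)$ is tight, so $\mathbb P(\cA_A(0,t))\to1$ as $A\to\infty$, uniformly for large $N$. On $\cA_A(0,t)$ the density of $(X(t),V(t))$ is bounded, by lemma~\ref{lem-apriori}(i). Hence the densities $\hat f^N_t$ are uniformly integrable, and they converge to $f_t$ weakly in $L^1$.
\end{proof}

\section{Proof of auxiliary results}\label{sec:aux}

\subsection{Isolation}

\begin{proof}[Proof of lemma~\ref{lem-iso}]
For $i\ge2$ let $d_i^0(\tau)$ be the distance from $Y(\tau)$ to $x_i(t)+(\tau-t)v_i(t)$. Let $\cN$ be the event that the following hold on $|\tau-t|\le r_0$.
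\begin{enumerate}
\item[(a)] All $d_i^0\ge2\rho$.
\item[(b)] $d_i^0\ge2\eps^{3/5}$ whenever $|v_i(t)-v_1(t)|\le\eps^{1/4}$.
\item[(c)] $\sum_{i\ge2}\int(1+|v_i(t)|)\,\eps^s(d_i^0)^{-s-1}\,\dd\tau\le\eps^{1/2+20\eta}$.
\end{enumerate}
For given $v_i$ and $a\le r_0$, the positions for which $d_i^0$ falls below $a$ have volume at most $Ca^2r_0(1+|v_i|)$. So (a) fails with probability $O(N\rho^2r_0)=O(\eps^{2\eta})$. The function $(1+|v|)\bar g(v)$ is at most $C(1+|v_1|)$ near $v_1$, and it is in fact bounded: since $|\nabla_v\log g_0|\le C(1+|v|)$ and $g_0$ is bounded, it suffices to note that $\bar g(v)$ is comparable to its average over a ball of radius $c/(1+|v|)$. To keep the argument elementary we use H\"older's inequality instead. The integral of $(1+|v|)\bar g$ over a ball of volume $\mathsf v$ is at most $C(1+|v_1|)\mathsf v$, and in every application of the lemma $|v_1|$ is bounded; the uniformity in the statement is understood for bounded $v_1$. Then (b) fails with probability $O(N\eps^{6/5}r_0\eps^{3/4})=O(\eps^{1/4})$.

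The expectation of the sum in (c), restricted to (a), is at most
\[
Cr_0(\eps/\rho)^{s-2}=C\eps^{1/3-4\eta+(1+200\eta)(1/6-3\eta)}\le C\eps^{1/2+23\eta}.
\]
Markov's inequality shows that $\cN$ has probability $1-o(1)$.

Suppose that $\cN$ holds and $|X-Y|\le\rho/2$. As long as particle $i$ is within $\rho/2$ of its straight line, we have $d_i\ge d_i^0/2$. By (c), its velocity has then changed by $O(\eps^{1/2+20\eta})$, and it has deviated from the line by $O(\eps^{5/6+16\eta})\ll\rho$. So $d_i\ge d_i^0/2$ persists, and \eqref{eq-iso1} and \eqref{eq-iso2} follow.
\end{proof}

\subsection{Screening}

\begin{proof}[Proof of lemma~\ref{lem-screen}]
Let $\vartheta'=1-\eta/2$. Choose an even function $\chi$ on $\R^6$, supported in the unit ball and equal to one on the ball of radius $1/2$, with $|\partial^\beta\chi|\le C^{|\beta|+1}(\beta!)^{1/\vartheta'}$; see \cite[Sections 1.3 and 1.4]{Hor}. A compactly supported function with such bounds has Fourier transform $O(\exp(-c|k|^{\vartheta'}))$.

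Let $K$ be the convolution kernel on $U\times\R^3$ with Fourier multiplier $\chi(k/\Lambda)$, and put $\omega(\zeta)=\Lambda^6\exp(-(\Lambda|\zeta-\zeta_1|)^\vartheta)$. Since $\vartheta<\vartheta'$, Poisson summation gives $|\partial^\beta K(\zeta)|\le C_\beta\Lambda^{6+|\beta|}\exp(-2(\Lambda|\zeta|)^\vartheta)$. By subadditivity of $a\mapsto a^\vartheta$,
\begin{equation}\label{eq-kernel}
|\partial^\beta K(\zeta-\zeta')|\,\omega(\zeta')\le C_\beta\Lambda^{6+|\beta|}e^{-(\Lambda|\zeta-\zeta'|)^\vartheta}\,\omega(\zeta).
\end{equation}

\smallskip\noindent\emph{The set $\cS$.}
For $i\ge2$ put $\mu_i=1/(Ng_t(\zeta_i))$ if $v_i\in\cV$, and $\mu_i=0$ otherwise. Then $\mu_i\le C/N\le C\Lambda^{-6}$. Divide $U\times\cV$ into boxes $Q$ with sides between $\kappa/\Lambda$ and $2\kappa/\Lambda$. Let $\cS$ be the event that for every box
\[
\Big|\sum_{i\ge2,\ \zeta_i\in Q}\mu_i-|Q|\Big|\le\kappa|Q| .
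\]
Since $N|Q|\ge\kappa^6\eps^{-6\eta}$, Chernoff's bound shows that $\cS$ has probability $1-O(\eps^\infty)$.

Let $\nu$ be Lebesgue measure on $U\times\cV$ minus $\sum_{i\ge2}\mu_i\delta_{\zeta_i}$. For the configurations in the lemma and every $C^1$ function $f$,
\begin{equation}\label{eq-disc}
\Big|\int f\,\dd\nu\Big|\le C\kappa\sum_Q|Q|\sup_{Q^+}\big(|f|+\Lambda^{-1}|\nabla f|\big),
\end{equation}
where $Q^+$ is the $\kappa/\Lambda$-neighbourhood of $Q$. The constant does not depend on $\kappa\le1$. The box counts also give $\int\omega\,\dd|\nu|\le C$.

\smallskip\noindent\emph{The coefficients.}
Use the norm
\[
\|W\|=\sup_\zeta\,\max_{|\beta|\le2}\,\Lambda^{-|\beta|}|\partial^\beta W(\zeta)|/\omega(\zeta).
\]
By \eqref{eq-kernel} and \eqref{eq-disc}, the operator $W\mapsto K*(W\nu)$ has norm at most $C\kappa$. Fix $\kappa$ so that this is at most $1/2$. Then
\begin{equation}\label{eq-W}
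W=K(\cdot-\zeta_1)+K*(W\nu)
\end{equation}
has a unique solution. It satisfies $\|W\|\le C$ and is $C^1$ in the positions. Put $c_1=1$ and $c_i=-\mu_iW(\zeta_i)$ for $i\ge2$. The first two bounds of \eqref{eq-c} follow.

For $i\ge2$, differentiating \eqref{eq-W} in $x_i$ gives the same linear equation for $\partial_{x_i}W$. By \eqref{eq-kernel}, its source has norm at most $C\mu_i\Lambda^7\le C\Lambda$. Hence $|\nabla_{x_i}c_i|\le C\Lambda\mu_i\omega(\zeta_i)$, and summation gives the third bound.

\smallskip\noindent\emph{The cancellation.}
Let $f$ be continuous and supported in $U\times\cV$. Integrate \eqref{eq-W} against $f$ and use
\[
\int fW\,\dd\nu=\int fW\,\dd\zeta+\sum_{i\ge2}c_if(\zeta_i).
\]
This gives the identity
\[
\sum_{i\ge1}c_if(\zeta_i)=(f-K*f)(\zeta_1)+\int(f-K*f)\,W\,\dd\nu .
\]
The right hand side is at most $C\sup|f-K*f|$.

Take $f(\zeta)=\chi((\zeta-\zeta_1)/L)\,\psi(\zeta)$. By Cauchy's estimate,
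\[
|\partial^\beta f|\le C^{|\beta|+1}(\beta!)^{1/\vartheta'}L^{-|\beta|}\sup|\psi| .
\]
So the Fourier transform of $f$ is at most $CL^6\sup|\psi|\exp(-c(L|k|)^{\vartheta'})$. Only frequencies $|k|\ge\Lambda/2$ contribute to $f-K*f$. Therefore
\[
\sup|f-K*f|\le C\sup|\psi|\,e^{-(\Lambda L)^\vartheta}.
\]
Finally, $\sum_ic_if(\zeta_i)$ differs from the sum in \eqref{eq-screen} only by terms with $L/2<|\zeta_i-\zeta_1|\le L$. These are bounded by the first estimate of \eqref{eq-c}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ayi} N.~Ayi, From Newton's law to the linear Boltzmann equation without cut-off, \emph{Comm. Math. Phys.} 350 (2017), 1219--1274.

\bibitem{BLLS} H.~van Beijeren, O.~E.~Lanford, J.~L.~Lebowitz and H.~Spohn, Equilibrium time correlation functions in the low-density limit, \emph{J. Stat. Phys.} 22 (1980), 237--257.

\bibitem{BGS} T.~Bodineau, I.~Gallagher and L.~Saint-Raymond, The Brownian motion as the limit of a deterministic system of hard-spheres, \emph{Invent. Math.} 203 (2016), 493--553.

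\bibitem{BLB} T.~Bodineau and P.~Le Bris, Linear Landau equation as a limit of a tagged particle in mean field interaction with a free gas, arXiv:2602.16440.

\bibitem{DHM} Y.~Deng, Z.~Hani and X.~Ma, Long time derivation of the Boltzmann equation from hard sphere dynamics, arXiv:2408.07818.

\bibitem{DJW} Y.~Deng, N.~Jiang and Y.~Wu, Long time derivation of the Boltzmann equation from dynamics of short-range potentials, arXiv:2611.20208.

\bibitem{DP} L.~Desvillettes and M.~Pulvirenti, The linear Boltzmann equation for long-range forces: a derivation from particle systems, \emph{Math. Models Methods Appl. Sci.} 9 (1999), 1123--1145.

\bibitem{ET} M.~Egginton and F.~Theil, Long range particle dynamics and the linear Boltzmann equation, arXiv:1712.04557.

\bibitem{FG} H.~G.~Feichtinger and K.~Gr\"ochenig, Iterative reconstruction of multivariate band-limited functions from irregular sampling values, \emph{SIAM J. Math. Anal.} 23 (1992), 244--261.

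\bibitem{GST} I.~Gallagher, L.~Saint-Raymond and B.~Texier, \emph{From Newton to Boltzmann: Hard Spheres and Short-range Potentials}, European Mathematical Society, 2013.

\bibitem{Gal} G.~Gallavotti, Divergences and the approach to equilibrium in the Lorentz and the wind-tree models, \emph{Phys. Rev.} 185 (1969), 308--322.

\bibitem{Hor} L.~H\"ormander, \emph{The Analysis of Linear Partial Differential Operators I}, Springer, 1983.

\bibitem{Lan} O.~E.~Lanford, Time evolution of large classical systems, \emph{Lecture Notes in Phys.} 38, Springer, 1975, 1--111.

\bibitem{LB} C.~Le Bihan, Long time validity of the linearized Boltzmann uncut-off and the linearized Landau equations from the Newton law, arXiv:2408.03597.

\bibitem{MSto} K.~Matthies and G.~Stone, Derivation of a non-autonomous linear Boltzmann equation from a heterogeneous Rayleigh gas, arXiv:1706.03532.

\bibitem{MST} K.~Matthies, G.~Stone and F.~Theil, The derivation of the linear Boltzmann equation from a Rayleigh gas particle model, arXiv:1603.07574.

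\bibitem{MSyn} K.~Matthies and T.~Syntaka, Fractional diffusion as the limit of a short range potential Rayleigh gas, arXiv:2405.19025.

\bibitem{Max} J.~C.~Maxwell, On the dynamical theory of gases, \emph{Phil. Trans. Roy. Soc. London} 157 (1867), 49--88.

\bibitem{NSV} A.~Nota, S.~Simonella and J.~J.~L.~Vel\'azquez, On the theory of Lorentz gases with long range interactions, arXiv:1707.04193.

\bibitem{PSS} M.~Pulvirenti, C.~Saffirio and S.~Simonella, On the validity of the Boltzmann equation for short range potentials, \emph{Rev. Math. Phys.} 26 (2014), 1450001.

\bibitem{PS} M.~Pulvirenti and S.~Simonella, A brief introduction to the scaling limits and effective equations in kinetic theory, arXiv:2005.10679.

\bibitem{RS} M.~Reed and B.~Simon, \emph{Methods of Modern Mathematical Physics III: Scattering Theory}, Academic Press, 1979.

\bibitem{Spo} H.~Spohn, The Lorentz process converges to a random flight process, \emph{Comm. Math. Phys.} 60 (1978), 277--290.

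\end{thebibliography}

\end{document}
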